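\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dof}{\mathrm{dof}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\phi}{\varphi}

\title{Interference alignment with finite channel diversity:\\ the gain is polylogarithmic for any number of users}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic open question about vector space interference alignment is how much it can gain over time sharing when only $L$ parallel channels are available. We prove that for the generic $K$-user interference channel with $N$ antennas per node, the gain is at most $(\log NL)^{O(1)}$, regardless of the number of users and of the number of streams each one sends. The Cadambe--Jafar scheme gains a factor of order $\sqrt{\log L}$ with single antennas. The best possible gain in that case is therefore $(\log L)^{\Theta(1)}$, and $D$ degrees of freedom cost $\exp(D^{\Theta(1)})$ parallel channels. The proof degenerates the generic channel to one built from a small family of hash functions, which we construct from quantum-proof randomness extractors.
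\end{abstract}

\section{Introduction}

Interference alignment promises that many users can share a wireless medium at little cost to each. The technique confines the unwanted signals at every receiver to a common subspace \cite{MMK08}. Cadambe and Jafar \cite{CJ08} used it to obtain $K/2$ degrees of freedom (dof) in the $K$-user interference channel, where time sharing gives only one. Their scheme, however, codes across a number of independently faded parallel channels that is at least exponential in $K^2$. At the other extreme, Bresler, Cartwright and Tse \cite{BCT11} showed that in the symmetric square MIMO channel with no time or frequency diversity, alignment improves on time sharing by a factor of at most $2$. They pointed to the case in between, with a finite number $L$ of parallel channels, as the one faced by a physical system.

In this paper we determine the largest gain available from $L$ parallel channels, up to a polynomial. For single-antenna nodes the result is as follows.

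\begin{theorem}\label{t:informal}
Let $D(L)$ be the largest total dof that vector space strategies achieve over $L\ge2$ generic parallel channels, with any number of users. There are absolute constants $c,C>0$ such that
$$
c\,(\log L)^{1/2}\le D(L)\le C\,(\log L)^{C}.
$$
\end{theorem}

The lower bound comes from the known scheme, and our contribution is the upper bound. We prove it for MIMO channels with any number of antennas. The proofs are in Section~\ref{s:proofs}.

Theorem~\ref{t:informal} has a simple meaning for large networks. Suppose that the diversity grows polynomially with the number of users, say $L=K^{10}$. The optimal average dof per user is then $(\log K)^{\Theta(1)}/K$. This is close to the $1/K$ of time sharing and far from the $1/2$ available with unlimited diversity. Even a total of $K^{0.01}$ dof requires $L$ to be exponential in a power of $K$.

\subsection{Related work}

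Bresler and Tse \cite{BT09} found the dof as a function of $L$ for three users. For $K\ge4$ users with equal signal dimensions, Li and \"Ozg\"ur \cite{LO16} proved the bound $\frac K2\big(1-\frac1{11\sqrt L}\big)$, and improved $\sqrt L$ to the order of $L^{1/4}$ when $K$ is large. These results limit the speed of convergence to $K/2$, but remain linear in $K$. Sun and Luo \cite{SL15} showed that the gain is at most $2$ if each user sends a single stream, and asked what is possible in general with polynomially many channel extensions. On the achievability side, \"Ozg\"ur and Tse \cite{OT09} reduced the diversity needed for linear scaling to $2^{O(K^2)}$.

The converse results for constant MIMO channels \cite{BCT11,RLL12} compare numbers of equations and unknowns. With parallel channels the equations can be highly redundant, and the scheme of \cite{CJ08} exploits exactly this. We know of no published upper bound that holds for all $K$, allows many streams per user, and is smaller than a power of $L$.

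Several of our tools come from other areas. We rescale subspaces as in Kempf and Ness \cite{KN79}, Barthe \cite{Bar98} and Forster \cite{For02}, and we deduce rank bounds from second moments after rescaling as in \cite{BDWY11}. The idea of using extractors to go beyond what eigenvalue bounds can prove is due to Wigderson and Zuckerman \cite{WZ99}. We rely on the theorem of De et al.\ \cite{DPVR12} that Trevisan's extractor \cite{Tre01} is sound against quantum side information; see \cite{CW26} for recent constructions of this kind. Its seed is too long to give a polylogarithmic bound directly. To shorten the seed we adapt to matrix-valued sources the lossless condenser and the disperser of Ta-Shma, Umans and Zuckerman \cite{TUZ07}, which build on \cite{NW94,NZ96}. We also need one hash function to serve a transmitter and a receiver at once, a requirement reminiscent of Muchnik's theorem with two conditions \cite{Muc02}. We meet it with a fixed point argument.

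\subsection{Interference channel model}

There are $K$ transmitter-receiver pairs, each node has $N$ antennas, and communication takes place over $L$ parallel subchannels. Signals are vectors in $\C^\Omega$, where $\Omega=[L]\times[N]$. Receiver $i$ observes
$$
y_i=H_{ii}x_i+\sum_{j\ne i}H_{ij}x_j+z_i,
$$
where $z_i$ is Gaussian noise and $H_{ij}$ is block diagonal, with one $N\times N$ block for each subchannel. A pair $(i,j)$ with $i\ne j$ is a \emph{cross link}. All nodes know the channel. The entries of the blocks are generic, meaning that they avoid a proper algebraic subset. This holds with probability one if they have a joint density.

\subsection{Vector space strategies and degrees-of-freedom}

A \emph{strategy} with signal dimensions $d_1,\dots,d_K$ consists of transmit spaces $U_i\subseteq\C^\Omega$ and receive spaces $V_i\subseteq\C^\Omega$, both of dimension $d_i$, such that
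\begin{equation}\label{e:orth}
v^TH_{ij}u=0\qquad\text{for all }u\in U_j,\ v\in V_i
\end{equation}
on every cross link, and
\begin{equation}\label{e:direct}
(v,u)\mapsto v^TH_{ii}u\quad\text{is nondegenerate on }V_i\times U_i
\end{equation}
for every $i$. Condition \eqref{e:orth} removes the interference and \eqref{e:direct} preserves the desired signal. When $L>1$ the second condition is not automatic.

For given dimensions, the channels admitting a strategy form a constructible set. Thus either a generic channel admits one or a generic channel admits none. We let $\dof(K,N,L)$ be the maximum of $(d_1+\dots+d_K)/(NL)$ over the dimensions of the first kind. Time sharing achieves $1$, so this normalized dof is the gain due to alignment.

\subsection{Main results}

Our main result is a converse that does not involve $K$. Logarithms are to base $2$.

\begin{theorem}\label{t:upper}
There is an absolute constant $C$ such that for all $K$, $N$ and $L$,
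$$
\dof(K,N,L)\le C(\log 2NL)^C .
$$
\end{theorem}

For comparison we record what the scheme of \cite{CJ08,OT09} gives.

\begin{theorem}\label{t:lower}
If $k\le K$ and $L\ge4^{k(k-1)}$, then $\dof(K,1,L)\ge k/6$.
\end{theorem}

Together these prove Theorem~\ref{t:informal}, which can also be read as follows.

\begin{corollary}[Diversity needed for $D$ dof]
For large $D$, the least $L$ at which some number of single-antenna users can achieve $D$ dof lies between $\exp(D^{c})$ and $\exp(CD^2)$, for absolute constants $c,C>0$.
\end{corollary}

\begin{remark}
Our exponent $C$ is large, and we do not determine whether the true exponent is $1/2$. We also leave open whether the dependence on $N$ can be removed. The theorem concerns independently faded subchannels and does not cover coding over repeated uses of the same subchannel.
\end{remark}

\section{Proof of main results}\label{s:proofs}

We move the generic channel to a special one where alignment can be ruled out directly. A limit of strategies still satisfies \eqref{e:orth}, though it may violate \eqref{e:direct}. Section~\ref{ss:degen} shows that some class of cross links can nevertheless be specialized at will, with little change in how the users' dimensions are spread over $\Omega$. We make each link in this class vanish outside a set of coordinates so small that the transmit space nearly fills it. We also attach signs to the links so that the receive spaces together occupy a noticeable part of the same set. This contradicts \eqref{e:orth}. The sets and signs must be chosen before the limiting strategy is known, so we need a short list of candidates that works for all subspaces. It is built in Sections~\ref{ss:hash} and~\ref{ss:rank}.

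Throughout, $n$ is a sufficiently large integer with $4K\le2^n$ and $NL\le2^n$. We regard $\Omega$ and $[K]$ as subsets of $\{0,1\}^n$. The symbol $\poly$ stands for a quantity $n^{O(1)}$ whose exponent depends only on the constant $c$ in the statement at hand, if there is one. Lists may contain repetitions. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We write $\langle A,B\rangle=\operatorname{Re}\tr A^*B$, and $B(\ell)$ is row $\ell$ of $B$. Hermitian matrices are compared in the semidefinite order. The symbol $\one_A$ denotes both an indicator vector and the corresponding diagonal matrix.

For a subspace $U\subseteq\C^\Omega$, let $U|_A$ be its projection to the coordinates in $A$. Call $A$ \emph{independent} if $\dim U|_A=|A|$, and a \emph{basis} if also $|A|=\dim U$. By Edmonds' theorem \cite{Edm70}, the convex hull of the indicator vectors of independent sets is
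$$
\PP(U)=\Big\{x\in\mathbb R_{\ge0}^\Omega:\ x(A):=\sum_{\ell\in A}x(\ell)\le\dim U|_A\text{ for all }A\Big\}.
$$
These polytopes and their Minkowski sums are closed under decreasing coordinates within $\mathbb R^\Omega_{\ge0}$. The following variant of the scaling in \cite{Bar98,For02} converts between polytopes and matrices.

\begin{lemma}\label{l:scale}
(a) If $\|B\|\le1$ and the columns of $B$ lie in $\Gamma U$ for a diagonal matrix $\Gamma$, then $(\|B(\ell)\|^2)_\ell\in\PP(U)$.

(b) If $z\in\sum_i\PP(V_i)$, there are a diagonal matrix $\Gamma$ and matrices $B_i$, with $\dim V_i$ columns lying in $\Gamma V_i$, such that $\|B_i\|\le1$ and $\sum_i\|B_i(\ell)\|^2=z(\ell)/2$ for all $\ell$.
\end{lemma}

\begin{proof}
For (a), note that $\|\one_AB\|_2^2\le\rank(\one_AB)\le\dim U|_A$.

For (b), let $T$ be the support of $z$ and let $\tilde V_i$ be a basis matrix of $V_i$. Given $\gamma\in\mathbb R^T$, let $\Gamma$ have entries $e^{\gamma_\ell/2}$ on $T$ and $0$ elsewhere. Put
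$$
F(\gamma)=\sum_i\ln\det(I+\tilde V_i^*\Gamma^2\tilde V_i).
$$
By the Cauchy--Binet formula, the $i$th determinant is a positive combination of the terms $e^{\gamma(A)}$, over the sets $A\subseteq T$ independent for $V_i$. Since $\sum_i\PP(V_i)$ contains the box $[0,z]$, we get
$$
F(\gamma)-\langle\gamma,z/2\rangle\ge\sum_\ell|\gamma_\ell|z(\ell)/2-\text{const}.
$$
The left side therefore attains its minimum. The vanishing of its gradient is the required identity for $B_i=\Gamma\tilde V_i(I+\tilde V_i^*\Gamma^2\tilde V_i)^{-1/2}$.
\end{proof}

\subsection{Degenerating the channel}\label{ss:degen}

Fix dimensions $d_i$ attaining $D=\dof(K,N,L)$, and put $d=\sum_id_i=DNL$. Consider tuples of subspaces $(U_i,V_i)_i$ with these dimensions. A tuple is \emph{aligned on} a set $E$ of cross links if \eqref{e:orth} holds on $E$. Its \emph{type} $\sigma$ is the list of the polytopes $\PP(U_i)$ and $\PP(V_i)$. There are finitely many types. A type is \emph{generic on $E$} if a generic choice of $(H_{ij})_{(i,j)\in E}$ admits an aligned tuple of that type. The channels admitting an aligned tuple of a given type form a constructible set. So if a generic channel admits one with type in some collection, then a member of the collection is generic.

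Let $\KK(\sigma)$ be the compact convex set of all $(x,y)$ with $x_i\in\PP(U_i)$, $y_i\in\PP(V_i)$, $x_i(\Omega)=y_i(\Omega)=d_i$ and
\begin{equation}\label{e:balance}
\sum_{j,a}x_j(t,a)=\sum_{i,a}y_i(t,a)\qquad\text{for every subchannel }t.
\end{equation}
If $\sigma$ is the type of a strategy, then $\KK(\sigma)\ne\varnothing$. Indeed, by \eqref{e:direct} and Cauchy--Binet, $H_{ii}$ has a nonzero minor whose rows are a basis for $V_i$ and whose columns are a basis for $U_i$. As $H_{ii}$ is block diagonal, these bases have equally many elements in each subchannel. This consequence of \eqref{e:direct} can be preserved in limits.

\begin{lemma}\label{l:closed}
Suppose that $\sigma$ is generic on $E$ and $\KK(\sigma)\neq\varnothing$. Then every channel on $E$ admits an aligned tuple whose type $\sigma'$ satisfies $\varnothing\ne\KK(\sigma')\subseteq\KK(\sigma)$.
\end{lemma}

\begin{proof}
Take an aligned tuple of type $\sigma$, with basis matrices $\tilde U_j,\tilde V_i$. For $\gamma\in\mathbb R^L$, let $\Gamma$ multiply subchannel $t$ by $e^{\gamma_t/2}$. The tuple $(\Gamma U_i,\Gamma^{-1}V_i)_i$ has the same type and is aligned for the same channel. Consider
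$$
F(\gamma)=\sum_j\ln\det(\tilde U_j^*\Gamma^2\tilde U_j)+\sum_i\ln\det(\tilde V_i^*\Gamma^{-2}\tilde V_i).
$$
Let $(x,y)\in\KK(\sigma)$. By Cauchy--Binet, the term for $U_j$ is at least $\sum_{t,a}\gamma_tx_j(t,a)$ minus a constant, and the term for $V_i$ is at least $-\sum_{t,a}\gamma_ty_i(t,a)$ minus a constant. By \eqref{e:balance}, $F$ is bounded below, so its gradient takes arbitrarily small values. Now $\partial F/\partial\gamma_t$ is the difference between the two sides of \eqref{e:balance}, evaluated at the diagonals of the orthogonal projections onto $\Gamma U_j$ and $\Gamma^{-1}V_i$.

Approach the given channel by generic ones, and choose for them aligned tuples of type $\sigma$ for which these differences tend to zero. Grassmannians are compact, so a subsequence converges to a tuple that is aligned for the given channel. Its polytopes are contained in those of $\sigma$, since ranks can only drop in a limit. The diagonals of its projections satisfy \eqref{e:balance}, so they form a point of $\KK(\sigma')$ by Lemma~\ref{l:scale}(a).
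\end{proof}

The next lemma contains everything we use about the original strategy.

\begin{lemma}\label{l:stable}
Suppose that $D\ge32n$, and let $E_1,\dots,E_M$ be disjoint sets of cross links, with $M\ge n^{10}$. Possibly after exchanging the roles of transmitters and receivers, there are an index $k$, a nonempty set $Y\subseteq\Omega$, powers of two $\Lambda\ge D/(32n)$ and $m\le m'\le2^n$, and sets $X_j,Z_i\subseteq Y$ with the following properties.
\begin{enumerate}
\item Each $\ell\in Y$ lies in exactly $\Lambda m$ of the sets $X_j$ and exactly $\Lambda m'$ of the sets $Z_i$.
\item For every choice of diagonal $Y\times Y$ matrices $H_{ij}$, $(i,j)\in E_k$, there are subspaces $U_j,V_i\subseteq\C^Y$ satisfying \eqref{e:orth} on $E_k$, and subsets $X_j^\circ\subseteq X_j$ and $Z_i^\circ\subseteq Z_i$, such that
\begin{align*}
\tfrac1m\one_{X_j^\circ}&\in\PP(U_j),&\sum_j|X_j^\circ|&\ge0.99\sum_j|X_j|,&\sum_j\dim U_j&\le32n^4\Lambda|Y|,\\
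\tfrac1{m'}\one_{Z_i^\circ}&\in\PP(V_i),&\sum_i|Z_i^\circ|&\ge0.99\sum_i|Z_i|,&\sum_i\dim V_i&\le32n^4\Lambda|Y|.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(x,y)$ be the sum of $-u\ln u$ over all coordinates $u$ of $(x,y)$. On any $\KK(\sigma)$ we have $0\le\Psi\le2dn$. Points of $\KK(\sigma)$ have total mass $2d$, so strong concavity of entropy (Pinsker's inequality) shows that the maximizer $w$ of $\Psi$ on $\KK(\sigma)$ satisfies
\begin{equation}\label{e:pinsker}
\Psi(w)-\Psi(w')\ge\|w-w'\|_1^2/(4d)\qquad\text{for all }w'\in\KK(\sigma).
\end{equation}
We proceed in rounds. Round $k$ starts with a type $\sigma_k$ that is generic on $E_k\cup\dots\cup E_M$ and has $\KK(\sigma_k)\ne\varnothing$. The original strategies provide $\sigma_1$. Let $w_k=(x,y)$ maximize $\Psi$ on $\KK(\sigma_k)$.

We first extract sets satisfying property 1. Let $z(t)$ be the common value in \eqref{e:balance}. The subchannels with $z(t)\ge DN/2$ carry at least half of the total $d$. On such a subchannel, the entries $x_j(t,a)\le1/K$ sum to at most $N\le z(t)/2$. The other entries fall into at most $n$ ranges $[2/m,4/m)$, where $m\le2^n$ is a power of two. One range contains at least $mz(t)/(8n)$ entries. Let $\Lambda$ be the power of two with
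$$
z(t)/(16nN)<\Lambda\le z(t)/(8nN),
$$
and select exactly $\Lambda mN$ entries from that range. List them transmitter by transmitter, and label them cyclically with $1,\dots,N$. The entries of one transmitter get distinct labels. So after renumbering each transmitter's antennas on subchannel $t$, every coordinate $(t,a)$ is selected by exactly $\Lambda m$ transmitters. Do the same for the receivers, obtaining $m'$.

The triple $(\Lambda,m,m')$ takes at most $n^3$ values, so one value occurs on subchannels whose $z(t)$ sum to at least $d/(2n^3)$. Let $Y$ consist of all coordinates of these subchannels, and let $X_j,Z_i\subseteq Y$ be the selected coordinates. Then property 1 holds and $\Lambda|Y|\ge d/(32n^4)$. Moreover $x_j\ge2/m$ on $X_j$ and $y_i\ge2/m'$ on $Z_i$. If property 2 holds we stop, exchanging the two sides if $m>m'$.

Otherwise, take diagonal matrices for which it fails. Extending them by zero and undoing the renumbering gives a channel on $E_k$. Apply Lemma~\ref{l:closed} with this channel on $E_k$ and an arbitrary one on $E_{k+1}\cup\dots\cup E_M$. Among the resulting types, one is generic on $E_{k+1}\cup\dots\cup E_M$. Call it $\sigma_{k+1}$. It is the type of a tuple aligned for the chosen channel on $E_k$, and $\varnothing\ne\KK(\sigma_{k+1})\subseteq\KK(\sigma_k)$.

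Let $w_{k+1}=(x',y')$ be its maximizer, and suppose that $\|w_{k+1}-w_k\|_1\le\Lambda|Y|/100$. Then $x'_j(\ell)\ge1/m$ for at least $99\%$ of the pairs $(j,\ell)$ with $\ell\in X_j$, and likewise for $y'$. Projecting the tuple to $Y$ would give the subspaces required in property 2, contrary to our choice of matrices. Hence $\|w_{k+1}-w_k\|_1>d/(3200n^4)$, and by \eqref{e:pinsker} the maximum of $\Psi$ drops by at least a constant times $d/n^8$. This cannot happen in $n^{10}$ rounds.
\end{proof}

\subsection{Hashing two sources at once}\label{ss:hash}

In this subsection $m\le 2^n$ is a power of two. An \emph{$m$-source} on $\C^r$ is a family $\rho=(\rho_\ell)_{\ell\in\{0,1\}^n}$ of $r\times r$ matrices with
$$
0\le\rho_\ell\le I/m,\qquad\Sigma:=\sum_\ell\rho_\ell\le I.
$$
The \emph{mass} of a set of indices is the sum of their traces $\tr\rho_\ell$. For a function $g$ on $\{0,1\}^n$, and for $\rho_\ell\ne0$, define
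$$
\Sigma^g_w=\sum_{g(\ell')=w}\rho_{\ell'},\qquad
\phi_m^\rho(\ell;g)=\frac{\tr\rho_\ell\,(I+m\Sigma^g_{g(\ell)})^{-1}}{\tr\rho_\ell}.
$$
Refining the fibers of $g$ can only increase $\phi$. As an example, let $r=1$ and let $\rho$ be uniform on a set of size $m$. Then $1/\phi$ is one more than the number of elements of the set in the fiber of $\ell$. So a large value of $\phi$ says that $g$ nearly isolates $\ell$.

\begin{theorem}\label{t:hash}
Fix $c>0$. There is a list $\FF$ of $\poly$ maps $\{0,1\}^n\to[m]$ with the following property. Each $m$-source on $\C^r$ has an exceptional set of mass at most $n^{-c}r$, such that if $\ell$ is exceptional for neither of two $m$-sources $\rho,\rho'$, then some $f\in\FF$ satisfies both
$$
\phi_m^\rho(\ell;f)\ge1/\poly\qquad\text{and}\qquad\phi_m^{\rho'}(\ell;f)\ge1/\poly .
$$
\end{theorem}

Indices with $\rho_\ell=0$ are always counted as exceptional. The two sources may have different dimensions.

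We will use the \emph{excess} $\ex_\theta(S)=\tr(S-\theta I)_+$ of a positive semidefinite matrix, and we put $\ex_\theta(\rho;g)=\sum_w\ex_\theta(\Sigma^g_w)$. Since $\ex_\theta(S)$ is the maximum of $\tr F(S-\theta I)$ over $0\le F\le I$, it is convex, monotone, and $1$-Lipschitz in the trace norm. The eigenvalues of $S$ above $2\theta$ sum to at most $2\,\ex_\theta(S)$.

We quote two facts from quantum information theory. First, let $X$ be a classical random variable and $Q$ a quantum system, with joint state $\sum_x|x\rangle\langle x|\otimes\sigma_x$, and let $\sigma=\sum_x\sigma_x$. The \emph{pretty good measurement} $\{\sigma^{-1/2}\sigma_x\sigma^{-1/2}\}$ returns $X$ with probability at least $2^{-H(X|Q)}\ge1-H(X|Q)$, where $H$ is von Neumann entropy. This is the monotonicity of the sandwiched R\'enyi divergence between orders $1$ and $2$ \cite{MDSFT13}. The second fact is the soundness of Trevisan's extractor.

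\begin{theorem}[{\cite[Section 5.1]{DPVR12}}]\label{t:dpvr}
There is a constant $0<c_0\le1$ with the following property. For $1\le k\le\nu$ and $0<\epsilon\le1/2$ there are maps $\Ext_y\colon\{0,1\}^\nu\to\{0,1\}^k$, indexed by seeds $y$ of $O(\log^3(\nu/\epsilon))$ bits, such that
$$
\E_y\sum_w\big\|\Sigma_w^{\Ext_y}-2^{-k}\Sigma\big\|_1\le\epsilon
$$
whenever $\tr\Sigma=1$ and $0\le\rho_\ell\le\sigma$ for all $\ell$, for some $\sigma$ with $\tr\sigma\le c_0\epsilon^42^{-k}$.
\end{theorem}

Consequently, for $0<\zeta\le1$ there are maps $\Ext_y$ into $[m]$, with the same seed length, such that every $m$-source on $\C^r$ indexed by $\{0,1\}^\nu$ satisfies
\begin{equation}\label{e:trev}
\E_y\,\ex_\theta(\rho;\Ext_y)\le\epsilon\tr\Sigma+\zeta r,\qquad\theta=\frac2{c_0\epsilon^4\zeta m}.
\end{equation}
To see this, take $k=\lfloor\log(c_0\epsilon^4\zeta m)\rfloor$. If $k<1$, a constant map works. If $\tr\Sigma\le\zeta r$, which always holds when $k>\nu$, there is nothing to prove. Otherwise apply Theorem~\ref{t:dpvr} to $\rho/\tr\Sigma$ with $\sigma=I/(m\tr\Sigma)$, and note that $\ex_\theta(2^{-k}\Sigma)=0$.

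For $\nu=n$ the number of seeds in \eqref{e:trev} is superpolynomial. We first reduce it when $m$ is small. Put $s=\lceil\log^4n\rceil$.

\begin{lemma}\label{l:small}
Fix $c>0$ and let $m\le2^s$. There are a list $\mathcal E$ of $\poly$ maps $\{0,1\}^n\to[m]$ and a number $\theta\le\poly/m$ such that every $m$-source on $\C^r$ satisfies
$$
\E_{e\in\mathcal E}\,\ex_\theta(\rho;e)\le0.005\tr\Sigma+n^{-c}r .
$$
\end{lemma}

\begin{proof}
We shorten the indices with the condenser of \cite{TUZ07} and then apply \eqref{e:trev}.

\paragraph{Step 1: one round of condensing.}
Let $\nu$ be large. Encode $x\in\{0,1\}^\nu$ as $\hat x\colon\{0,1\}^l\to\{0,1\}$, using a code of relative distance $1/4$ and length $\nu\le2^l=O(\nu)$. Let $b=\lceil\nu^{1/4}\rceil$, and choose sets $S_1,\dots,S_b\subseteq[l]\times[256]$ of size $l$ with pairwise intersections at most $l/4$. Graphs of random functions $[l]\to[256]$ will do, since each pair fails with probability at most $2^{-l}$.

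Let $z$ be a uniform bit string indexed by $[l]\times[256]$. A seed consists of a uniform $a\in[b]$ and the bits of $z$ outside $S_a$. The condenser outputs the values $\hat x(z|_{S_{a'}})$ for all $a'<a$ and all settings of the bits in $S_a\cap S_{a'}$. There are $\nu^{O(1)}$ seeds, and the output has at most $b2^{l/4}\le\nu^{3/4}$ bits.

Suppose that $H(X|Q)\le h$. Let $Q'$ consist of $Q$, the seed and the output on $X$. We claim that the pretty good measurement on $Q'$ returns a guess $X'$ with $\Pr(X'\ne X)\le4h/b$. By the chain rule,
$$
\sum_{a}H\big(\hat X(z|_{S_a})\,\big|\,Q,\ z,\ \hat X(z|_{S_{a'}})\text{ for }a'<a\big)\le H(X|Q)\le h.
$$
Everything conditioned on in the $a$th term is determined by $Q'$ and $u=z|_{S_a}$, and $u$ is uniform and independent of $(X,Q')$. Therefore $\E_uH(\hat X(u)|Q')\le h/b$. For each $u$, the bit $\hat X'(u)$ is the outcome of the pretty good measurement for the bit $\hat X(u)$. So $\Pr(\hat X'(u)\ne\hat X(u))\le h/b$ for uniform $u$, and the distance of the code gives the claim.

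\paragraph{Step 2: a state of low entropy.}
Let $\omega=(\omega_\ell)$ have independent entries, uniform in $[0,1/m]$. Let $\rho^\omega_\ell$ be $1/m$ times the projection onto the eigenvectors of $\rho_\ell$ with eigenvalue above $\omega_\ell$. Then $\E\rho_\ell^\omega=\rho_\ell$. Only finitely many families $\rho^\omega$ occur, so we treat $\omega$ as discrete. We may assume that $t=\tr\Sigma$ is positive. The sum $\Sigma^\omega=\sum_\ell\rho_\ell^\omega$ satisfies $\E\tr(\Sigma^\omega)^2\le\tr\Sigma^2+t/m\le2t$.

Consider the state with blocks $\Pr(\omega)\rho^\omega_\ell/t$, where $X=\ell$ and $Q$ consists of $\omega$ and $\C^r$. By Jensen's inequality,
$$
H(X|Q)=\log m+\frac1t\,\E\tr\Sigma^\omega\log\Sigma^\omega\le\log m+1\le s+1 .
$$
The same bound holds for any function of $X$.

\paragraph{Step 3: iteration.}
Apply Step 1 repeatedly, with independent seeds, until the length is at most $\nu_*=2^{(\log n)^{1/3}}$. This takes $p=O(\log\log n)$ rounds. The logarithms of the lengths decrease geometrically, so there are $\poly$ seeds in all. Let $g_k(\ell)$ be the string after $k$ rounds, and put $g=g_p$. Each round can be undone with error at most $\delta=4(s+1)\nu_*^{-1/4}$.

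Fix the seeds and $\omega$. Let $M^k_u$ be the measurement operator for guessing $g_k(\ell)=u$ from $g_{k+1}(\ell)$ and $\C^r$. Its sum over the strings $u$ with a given image is at most $I$. Put
$$
A_\ell=(\rho^\omega_\ell)^{1/2},\qquad
\tilde A_\ell=(M^{p-1}_{g_{p-1}(\ell)})^{1/2}\cdots(M^0_{g_0(\ell)})^{1/2}A_\ell .
$$
Summing over one level at a time gives $\sum_{g(\ell)=w}\tilde A_\ell\tilde A_\ell^*\le I/m$. Since $AA^*\le2\tilde A\tilde A^*+2(A-\tilde A)(A-\tilde A)^*$, it follows that
$$
\ex_{2/m}(\rho^\omega;g)\le2\sum_\ell\|A_\ell-\tilde A_\ell\|_2^2 .
$$
Telescoping gives $\|A_\ell-\tilde A_\ell\|_2\le\sum_k\|(I-(M^k_{g_k(\ell)})^{1/2})A_\ell\|_2$, and $(I-M^{1/2})^2\le I-M$ when $0\le M\le I$. So the right side of the display has mean at most $2p^2\delta t=o(t)$. By convexity, $\E\,\ex_{2/m}(\rho;g)=o(t)$ as well.

Finally, cap the eigenvalues of each $\Sigma^g_w$ at $2/m$. This changes these matrices by $\ex_{2/m}(\rho;g)$ in total trace norm, and leaves twice an $m$-source indexed by strings of length at most $\nu_*$. Apply \eqref{e:trev} to that source with $\epsilon=0.001$ and $\zeta=n^{-c}/2$. The seed has $O(\log^3\nu_*)=O(\log n)$ bits, so the maps $\Ext_y\circ g$ form the required list.
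\end{proof}

For general $m$ write $m=m_1m_2$, where $m_2=\min(m,2^s)$. The next lemma uses the output of Lemma~\ref{l:small} as the seed in \eqref{e:trev}. Informally, its hypothesis says that on the part of the source selected by the matrices $\Delta_w$, the function $g$ captures all but $\log m_2$ bits of the entropy.

\begin{lemma}\label{l:block}
Fix $c>0$ and put $\eta=n^{-c}$. For each function $g$ on $\{0,1\}^n$ there is a list $\FF(g)$ of $\poly$ maps into $[m]$ with the following property. Let $\rho$ be an $m$-source on $\C^r$, and suppose that
\begin{equation}\label{e:delta}
0\le\Delta_w\le(I+m_1\Sigma_w^g)^{-1},\qquad\sum_w\Delta_w\le4m_1I .
\end{equation}
Then, outside a set of mass at most $\eta r$, every $\ell$ with $\tr\rho_\ell\Delta_{g(\ell)}\ge\eta\tr\rho_\ell$ satisfies $\phi^\rho_m(\ell;f)\ge1/\poly$ for more than half of the $f\in\FF(g)$.
\end{lemma}

\begin{proof}
Label the values of $g$ by $n$-bit strings. The list consists of the maps
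$$
f_e(\ell)=\big(e(\ell),\ \Ext_{e(\ell)}(g(\ell))\big)\in[m_2]\times[m_1],\qquad e\in\mathcal E.
$$
Here $\mathcal E$ comes from Lemma~\ref{l:small} for $m_2$, with constant $4c+1$. The maps $\Ext_y$ come from \eqref{e:trev} for $m_1$, with $\epsilon=\zeta=1/\poly$ chosen below. If $m_1>1$, then $m_2=2^s$ and $e(\ell)$ is long enough to serve as the seed. If $m_1=1$, the maps $\Ext_y$ are constant. Below, $P_1,P_2,P_3\le\poly$ depend only on $n$ and $c$.

Let $\mathcal B$ be the set of $\ell$ that satisfy the hypothesis but fail the conclusion, with $\eta^2/(64(1+P_3))$ in place of $1/\poly$. Suppose that its mass exceeds $\eta r$. Let $\Pi_w$ project onto the eigenvectors of $\Delta_w$ with eigenvalue at least $\eta/2$. Then $\Pi_w\le2\Delta_w/\eta$, and so
$$
\sum_w\Pi_w\le\frac{8m_1}\eta I,\qquad\Pi_w\Sigma^g_w\Pi_w\le\frac2{\eta m_1}\Pi_w .
$$
Put $A_\ell=\rho_\ell^{1/2}$. Let $B_\ell=\Pi_{g(\ell)}A_\ell$ for $\ell\in\mathcal B$, and $B_\ell=0$ otherwise. Since $\Delta_w\le\Pi_w+\eta I/2$, we have $\|B_\ell\|_2^2\ge\frac\eta2\|A_\ell\|_2^2$ on $\mathcal B$. In particular $\beta:=\sum_\ell\|B_\ell\|_2^2\ge\eta^2r/2$.

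For each $w$, the matrices $\frac{\eta m_1}2B_\ell B_\ell^*$ with $g(\ell)=w$ form an $m_2$-source on the range of $\Pi_w$. These ranges have total dimension at most $8m_1r/\eta$. Apply Lemma~\ref{l:small} to each of these sources. Given $e$, consider for each $(w,y)$ the sum of $B_\ell B_\ell^*$ over the $\ell$ with $g(\ell)=w$ and $e(\ell)=y$. Obtain $B'_\ell$ from $B_\ell$ by projecting away the eigenvectors of this sum with eigenvalue above $P_1/m$. For a suitable $P_1$, the lemma gives
\begin{equation}\label{e:first}
\sum_{g(\ell)=w,\ e(\ell)=y}B'_\ell B_\ell'^*\le\frac{P_1}m\Pi_w,\qquad
\E_e\sum_\ell\|B_\ell-B'_\ell\|_2^2\le0.01\beta+\frac{32\eta^2r}n\le0.02\beta .
\end{equation}

Next, the matrices $\frac\eta{8m_1}\Pi_w$ form an $m_1$-source. Put $\Pi_{y,v}=\sum_{\Ext_y(w)=v}\Pi_w$. By \eqref{e:trev}, for a suitable $P_2$, the eigenvalues above $P_2$ of all the matrices $\Pi_{y,v}$, $(y,v)\in[m_2]\times[m_1]$, sum to at most $32\epsilon mr/\eta$. When $f_e(\ell)=(y,v)$, obtain $B''_\ell$ from $B'_\ell$ by projecting away the corresponding eigenvectors of $\Pi_{y,v}$. By \eqref{e:first}, if $\epsilon=1/\poly$ is small enough, then for every $e$
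\begin{equation}\label{e:second}
\sum_{f_e(\ell)=(y,v)}B''_\ell B_\ell''^*\le\frac{P_1P_2}mI,\qquad
\sum_\ell\|B'_\ell-B''_\ell\|_2^2\le\frac{32\epsilon P_1r}\eta\le\frac{\eta^4r}{1280}.
\end{equation}
Write $S_\ell=m\Sigma^{f_e}_{f_e(\ell)}$. The first inequality in \eqref{e:second} gives $\sum_\ell\tr B_\ell''^*S_\ell B''_\ell\le P_1P_2r$. Put $P_3=20P_1P_2/\eta^2$.

Choose $e$ uniformly, and choose $\ell$ with probability $\|B_\ell\|_2^2/\beta$. By Markov's inequality, each of the conditions
$$
\|B'_\ell\|_2^2\ge\tfrac12\|B_\ell\|_2^2,\qquad
\|B'_\ell-B''_\ell\|_2\le\tfrac\eta8\|A_\ell\|_2,\qquad
\tr B_\ell''^*S_\ell B''_\ell\le P_3\|A_\ell\|_2^2
$$
fails with probability at most $0.1$. So some $\ell\in\mathcal B$ satisfies all three for more than half of the $e$. As $B'_\ell$ is an orthogonal projection applied to $A_\ell$, we have $\langle B'_\ell,A_\ell\rangle=\|B'_\ell\|_2^2$. The first two conditions then give $\langle B''_\ell,A_\ell\rangle\ge\frac\eta8\|A_\ell\|_2^2$. By Cauchy--Schwarz and the third condition,
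$$
\langle B''_\ell,A_\ell\rangle^2\le\tr B_\ell''^*(I+S_\ell)B''_\ell\cdot\tr A_\ell^*(I+S_\ell)^{-1}A_\ell\le(1+P_3)\|A_\ell\|_2^4\,\phi_m^\rho(\ell;f_e).
$$
Hence $\phi^\rho_m(\ell;f_e)\ge\eta^2/(64(1+P_3))$ for these $e$, which contradicts $\ell\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hash}]
Write $R_w=(I+m_1\Sigma_w^g)^{-1}$. There are two simple ways to satisfy \eqref{e:delta}. If $g$ takes at most $m_1$ values, take $\Delta_w=R_w$. If $g$ splits each fiber $w^-$ of a coarser function into at most four fibers $w$, take $\Delta_w=R_w-R_{w^-}$. In the second case $0\le\Delta_w\le I-R_{w^-}\le m_1\Sigma_{w^-}$, which gives the bound on the sum.

\paragraph{One source.}
Let $g_p(\ell)$ be the first $p$ bits of $\ell$. Use the first choice of $\Delta$ for $p=0$, and the second, relative to $g_{p-1}$, for $1\le p\le n$. For each $\ell$ these $n+1$ matrices telescope to $(I+m_1\rho_\ell)^{-1}\ge I/2$. So $\tr\rho_\ell\Delta_{g_p(\ell)}\ge\tr\rho_\ell/(2n+2)$ for some $p$. By Lemma~\ref{l:block} with a large enough constant, the list $\bigcup_p\FF(g_p)$ proves the theorem in the case $\rho=\rho'$. This holds for every $m$.

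\paragraph{Two sources.}
Write $m_1=2^k$. An $m$-source is also an $m_1$-source. By the case just proved, there are a list $\FF_1$ of $\poly$ maps into $\{0,1\}^k$ and a number $\gamma\ge1/\poly$ such that, outside a set of mass $n^{-c}r/2$, each $\ell$ has $\phi^\rho_{m_1}(\ell;f)\ge(k+1)\gamma$ for some $f\in\FF_1$.

For $f,f'\in\FF_1$ and $0\le p,p'\le k$, let $g_{p,p'}$ consist of the first $p$ bits of $f$ and the first $p'$ bits of $f'$. Use the first choice of $\Delta$ if $p=0$ or $p'=0$, and otherwise the second, relative to $g_{p-1,p'-1}$. Let $\FF$ be the union of all the lists $\FF(g_{p,p'})$. Choose $\eta\le\gamma$ so small that the exceptional sets from all these applications of Lemma~\ref{l:block} have total mass at most $n^{-c}r/2$. Together with the earlier set, they form the exceptional set of $\rho$.

Let $\ell$ be exceptional for neither $\rho$ nor $\rho'$. Choose $f\in\FF_1$ as above for $\rho$, and $f'\in\FF_1$ for $\rho'$. Put
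$$
\alpha(p,p')=\phi^\rho_{m_1}(\ell;g_{p,p'}),\qquad\alpha'(p,p')=\phi^{\rho'}_{m_1}(\ell;g_{p,p'}).
$$
Both functions are nondecreasing in each argument, and $\alpha(k,p')$ and $\alpha'(p,k)$ are always at least $(k+1)\gamma$. We may therefore define
$$
a(p')=\min\{p:\alpha(p,p')\ge(p+1)\gamma\},\qquad a'(p)=\min\{p':\alpha'(p,p')\ge(p'+1)\gamma\}.
$$
These maps are nonincreasing, so $a\circ a'$ is a nondecreasing map of $\{0,\dots,k\}$ to itself. It has a fixed point $p$. Put $p'=a'(p)$, so that $p=a(p')$.

Both $\alpha(p,p')$ and $\alpha'(p,p')$ are at least $\gamma$. If $p,p'\ge1$, then minimality gives $\alpha(p-1,p'-1)\le\alpha(p-1,p')<p\gamma$. Hence $\alpha(p,p')-\alpha(p-1,p'-1)\ge\gamma$, and likewise for $\alpha'$. In all cases $\ell$ satisfies the hypothesis of Lemma~\ref{l:block} for both sources, with the same function $g_{p,p'}$. More than half of $\FF(g_{p,p'})$ works for each source, so some member works for both.
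\end{proof}

\subsection{Rank estimates}\label{ss:rank}

We first restate Theorem~\ref{t:hash} for subspaces. Projecting to a fiber of a good hash function multiplies the density of a subspace by nearly $m$.

\begin{lemma}\label{l:dense}
There is $P\le\poly$ such that for each power of two $m\le2^n$ there is a list $\FF$ of $P$ maps $\Omega\to[m]$ with the following property. To each subspace $U$ and each $x\in\PP(U)$ with entries at most $1/m$, one can assign subsets $X^{\rm bad}$ and $X^f$, $f\in\FF$, of the support of $x$ such that:
\begin{enumerate}
\item $x(X^{\rm bad})\le n^{-5}\dim U$;
\item $\frac mP\,x\cdot\one_{X^f\cap f^{-1}(v)}\in\PP(U)$ for all $f\in\FF$ and $v\in[m]$;
\item if $(V,y)$ is another such pair, with sets $Z^{\rm bad}$ and $Z^f$, then every $\ell$ that lies in both supports and in neither bad set lies in $X^f\cap Z^f$ for some $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
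Let $B$ be given by Lemma~\ref{l:scale}(b) for $U$ and $x$. The matrices $\rho_\ell=B(\ell)^*B(\ell)$ form an $m$-source on $\C^{\dim U}$, with traces $x(\ell)/2$. Apply Theorem~\ref{t:hash} with $c=6$. Let $X^{\rm bad}$ be the exceptional part of the support, and let $X^f=\{\ell:\phi^\rho_m(\ell;f)\ge2/P\}$. For large enough $P$ this gives properties 1 and 3. For $S=f^{-1}(v)$, the matrix $\sqrt m\,\one_SB(I+mB^*\one_SB)^{-1/2}$ has norm at most $1$, and its row $\ell\in S$ has squared norm $m\,x(\ell)\phi^\rho_m(\ell;f)/2$. Lemma~\ref{l:scale}(a) gives property 2.
\end{proof}

Once a subspace has moderate density, one more hash makes it nearly full. Let $q$ be a prime, and read $\ell\in\{0,1\}^n$ as a polynomial of degree less than $n$ over $\F_q$. For $\xi,a\in\F_q$ put $\Omega_{\xi,a}=\{\ell:\ell(\xi)=a\}$. Two distinct points lie together in at most $n$ of these sets. We write $U^\perp$ for the annihilator of $U$ under the form $v^Tu$, and $\C^S$ for the vectors supported in $S$.

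\begin{lemma}\label{l:full}
For any subspace $U$, any $X\subseteq\Omega$ and any $\delta>0$, there is $T\subseteq X$ such that
$$
\dim U|_{X\setminus T}\le\delta|X|\qquad\text{and}\qquad
\sum_{\xi,a}\dim\big(U^\perp\cap\C^{X\cap\Omega_{\xi,a}}\big)\big|_T\le\frac{2n}\delta|X| .
$$
\end{lemma}

\begin{proof}
Choose $T$ so that $X\setminus T$ minimizes $\dim U|_A-\delta|A|$ over $A\subseteq X$. Comparison with $A=\varnothing$ gives the first inequality. Let $U'$ consist of the vectors in $U$ that vanish on $X\setminus T$. For $A\subseteq T$, minimality gives
$$
\dim U'|_A=\dim U|_{A\cup(X\setminus T)}-\dim U|_{X\setminus T}\ge\delta|A|.
$$
Thus $\delta\one_T\in\PP(U')$. Take $B$ from Lemma~\ref{l:scale}(b) and put $G=BB^*$. Its diagonal equals $\delta/2$ on $T$, and $\|G\|_2^2\le\tr G=\delta|T|/2$.

Let $A=T\cap\Omega_{\xi,a}$, and let $G_A$ be the principal submatrix on $A$. A vector in $U^\perp\cap\C^{X\cap\Omega_{\xi,a}}$, restricted to $A$, annihilates $U'|_A$. So the corresponding term of the sum is at most
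$$
|A|-\dim U'|_A\le|A|-\rank G_A\le\Big\|\frac2\delta G_A-I\Big\|_2^2=\frac4{\delta^2}\sum_{\ell\ne\ell'\in A}|G_{\ell\ell'}|^2 .
$$
Summing over $(\xi,a)$ counts each pair at most $n$ times.
\end{proof}

The last estimate concerns the receivers. Their spaces may be thin and may all coincide. A short list of sign patterns pulls them apart, and the resulting rank bound passes to subsets of the receivers and of the coordinates.

\begin{lemma}\label{l:twist}
There are $P\le\poly$ and a list $\TT$ of $P$ families $\tau=(\tau_i)_{i\in[K]}$ of diagonal $\pm1$ matrices with the following property. Suppose that $I_0\subseteq[K]$, $\lambda\ge4$ and $\lambda\one_W\in\sum_{i\in I_0}\PP(V_i)$. Then there are $\tau\in\TT$ and real weights $\pi_i(\ell)$, for $i\in I_0$ and $\ell\in W$, such that
$$
|\pi_i(\ell)|\le\frac1\lambda,\qquad\sum_i|\pi_i(\ell)|\le1,\qquad\sum_{i,\ell}\pi_i(\ell)\ge\frac{|W|}P,
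$$
and such that for all $I_1\subseteq I_0$ and $A\subseteq W$,
\begin{equation}\label{e:rank}
\Big(\sum_{i\in I_1,\ \ell\in A}\pi_i(\ell)\Big)^2\le|A|\cdot\dim\sum_{i\in I_1}(\tau_iV_i)|_A .
\end{equation}
\end{lemma}

\begin{proof}
For each power of two $m\le2^n$, choose diagonal $\pm1$ matrices $\chi_1,\dots,\chi_m$ whose diagonal entries satisfy $|\sum_w\chi_w(\ell)\chi_w(\ell')|^2\le4nm$ for all $\ell\ne\ell'$. Random signs work by Hoeffding's inequality. Let $\TT$ consist of the families $\tau_i=\chi_{f(i)}$, for all $m$ and all $f$ in the list of Theorem~\ref{t:hash} with $c=1$.

Assume that $W\neq\varnothing$, and take $B_i$ from Lemma~\ref{l:scale}(b). The matrix $S=\sum_iB_iB_i^*$ on $\C^W$ has diagonal $\lambda/2$ and norm at most $K$. Its eigenvalues up to $\lambda/4$ contribute at most half of its trace. So for some power of two $m\le2K$, the spectral projection $\Pi$ of $S$ for the interval $(m/2,m]$ has rank $r$ with
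$$
mr\ge\lambda|W|/(4n).
$$
Since $\Pi\le2S/m$, we also have $\Pi_{\ell\ell}\le\lambda/m$.

The matrices $\rho_i=\Pi B_iB_i^*\Pi/m$ form an $m$-source on the range of $\Pi$, of mass at least $r/2$. Apply Theorem~\ref{t:hash} and average over the list. This gives an $f$ with $\sum_i\tr\rho_iR_{f(i)}\ge r/P_1$, where $R_w=(I+m\Sigma^f_w)^{-1}$ and $P_1\le\poly$. Put $\tau_i=\chi_{f(i)}$ and $B'_i=\tau_iR_{f(i)}\Pi B_i$. As $R_w(m\Sigma^f_w)R_w\le\Pi$, we get
$$
\sum_i\langle B'_i,\tau_iB_i\rangle\ge\frac{mr}{P_1},\qquad
S':=\sum_iB'_iB_i'^*\le\sum_w\chi_w\Pi\chi_w .
$$
Computing the Frobenius norm of the last sum entry by entry gives
$$
\tr S'^2\le m^2\sum_\ell\Pi_{\ell\ell}^2+4nm\|\Pi\|_2^2\le(\lambda+4n)mr\le2n\lambda mr .
$$

Put $P_2=4nP_1$. Obtain $\tilde B_i$ from $B'_i$ by projecting away the eigenvectors of $S'$ with eigenvalue above $P_2^2\lambda$. Then $\sum_i\|B'_i-\tilde B_i\|_2^2\le2nmr/P_2^2$, while $\sum_i\|B_i\|_2^2=\lambda|W|/2\le2nmr$. Using Cauchy--Schwarz for the first inequality below, we have
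$$
\sum_i\langle\tilde B_i,\tau_iB_i\rangle\ge\frac{mr}{2P_1}\ge\frac{\lambda|W|}{8nP_1},\qquad
\sum_i\tilde B_i\tilde B_i^*\le P_2^2\lambda I,\qquad\|\tilde B_i\|\le1 .
$$
Define $\pi_i(\ell)=\langle\tilde B_i(\ell),(\tau_iB_i)(\ell)\rangle/(P_2\lambda)$. The three bounds on the weights follow from the display and Cauchy--Schwarz.

For \eqref{e:rank}, let $\tilde B$ and $B$ be formed by placing the matrices $\tilde B_i$ and $\tau_iB_i$, $i\in I_1$, side by side and keeping the rows in $A$. Then
$$
\langle\tilde B,B\rangle^2\le\|\tilde B\|^2\,\|B\|_2^2\,\rank B\le P_2^2\lambda^2|A|\rank B .
$$
The scaling $\Gamma$ from Lemma~\ref{l:scale} is diagonal and common to all $i$, so $\rank B\le\dim\sum_{i\in I_1}(\tau_iV_i)|_A$.
\end{proof}

\subsection{The converse and the achievable scheme}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
We first bound the number of users by the dimension count of \cite{BCT11,RLL12}. Discard the users with $d_i=0$. By \eqref{e:direct}, each remaining user has vectors $u_i\in U_i$ and $v_i\in V_i$ that are both nonzero on some common subchannel. Hence there are a subchannel and a set of $k\ge K/L$ users such that a generic channel admits vectors, nonzero on that subchannel, with $v_i^TH_{ij}u_j=0$ for all distinct $i,j$ in the set. For fixed vectors these are $k(k-1)$ independent linear conditions on the channel. Up to scaling, the vectors range over a variety of dimension $2k(NL-1)$. So $k-1\le2(NL-1)$, and $K\le2NL^2$.

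We may therefore take $n=O(\log2NL)$, and it suffices to prove that $D\le\poly$. Fix an integer $P$ with $n^{10}\le P\le\poly$ that serves in both Lemma~\ref{l:dense} and Lemma~\ref{l:twist}. Suppose for a contradiction that $D\ge32nP^{70}$.

\paragraph{Step 1: coloring the links.}
Color $[K]\times[K]$ with the colors $[P]^3$ so that in every $P^{11}\times P^{11}$ submatrix, each color has frequency within $P^{-5}/2$ of $P^{-3}$. A random coloring works, by Hoeffding's inequality and a union bound.

The coloring has the following sampling property. Fix a color and real weights $\pi_i$ with $\sum_i|\pi_i|\le1$ and $|\pi_i|\le P^{-17}$. Then all but at most $P^{11}$ indices $j$ satisfy
\begin{equation}\label{e:sample}
\sum_{i\ne j:\ (i,j)\text{ has the color}}\pi_i\ \ge\ P^{-3}\sum_i\pi_i-P^{-5}.
\end{equation}
Indeed, let $J$ be any set of $P^{11}$ indices. For all but $2P^{11}$ indices $i$, the frequency of the color in $\{i\}\times J$ is within $P^{-5}/2$ of $P^{-3}$. So the mean over $j\in J$ of the left side of \eqref{e:sample} is at least
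$$
P^{-3}\sum_i\pi_i-P^{-5}/2-(2P^{11}+1)P^{-17},
$$
and some $j\in J$ satisfies \eqref{e:sample}. The same holds with the two sides exchanged.

Let $E_k$ be the set of cross links whose color has first coordinate $k$. Lemma~\ref{l:stable} provides $k,Y,\Lambda,m,m',X_j,Z_i$, with $\Lambda\ge P^{70}$. Let $\FF$ be the list of Lemma~\ref{l:dense} for $m$. We read the other two coordinates of the color of a link in $E_k$ as a pair $(f,\tau)\in\FF\times\TT$.

\paragraph{Step 2: the special channel.}
Choose a prime $q$ with $P^{22}<q\le2P^{22}$. A \emph{cell} is a triple $(v,\xi,a)\in[m]\times\F_q^2$, and there are $\kappa=mq^2$ cells. Put $\mu=P^4\kappa\le P^{49}m$.

Distribute the receivers into $\mu$ \emph{buckets} so that, for every $\ell\in Y$, each bucket has at most $2\Lambda m'/\mu$ receivers with $\ell\in Z_i$. Assign a cell $\Phi(b,j)$ to each bucket $b$ and transmitter $j$ so that:
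\begin{itemize}
\item[(A)] for each transmitter, each cell is assigned to at most $2\mu/\kappa$ buckets;
\item[(B)] for all sets $\mathcal B$ of buckets and $J$ of transmitters with $|\mathcal B|,|J|\ge P\kappa$, each cell is assigned to at least $|\mathcal B||J|/(2\kappa)$ pairs in $\mathcal B\times J$.
\end{itemize}
Uniformly random choices have all these properties, by Chernoff bounds. For (B) it is enough to consider sets of size exactly $P\kappa$. Each of the at most $e^{4nP\kappa}$ resulting conditions fails with probability at most $e^{-P^2\kappa/8}$.

Suppose that $(i,j)\in E_k$ has color $(f,\tau)$, that $i$ is in bucket $b$, and that $\Phi(b,j)=(v,\xi,a)$. Set
\begin{equation}\label{e:special}
H_{ij}=\tau_i\,\one_{X_j\cap f^{-1}(v)\cap\Omega_{\xi,a}} .
\end{equation}
Let $U_j,V_i,X_j^\circ,Z_i^\circ$ be given by Lemma~\ref{l:stable} for this channel.

\paragraph{Step 3: choosing the hash function.}
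Apply Lemma~\ref{l:dense} to the pairs $(U_j,\frac1m\one_{X_j^\circ})$ and $(V_i,\frac1{m'}\one_{Z_i^\circ})$, obtaining sets $X_j^f$ and $Z_i^f$. By the bound on $\sum_j\dim U_j$, at most $2\%$ of the pairs $(j,\ell)$ with $\ell\in X_j$ have $\ell\notin X_j^\circ$ or $\ell\in X_j^{\rm bad}$. The same holds for the receivers. Hence at least $96\%$ of the triples $(i,j,\ell)$ with $\ell\in X_j\cap Z_i$ have $\ell\in X_j^f\cap Z_i^f$ for some $f$. Fix an $f$ that works for at least a fraction $1/(2P)$ of the triples.

Apply Lemma~\ref{l:full} to $U_j$ and each set $X_j\cap f^{-1}(v)$, with $\delta=1/(4P^2)$. Let $T_j\subseteq X_j$ be the union of the resulting sets. Define
$$
\epsilon_j(v,\xi,a)=\dim\big(U_j^\perp\cap\C^{X_j\cap f^{-1}(v)\cap\Omega_{\xi,a}}\big)\big|_{T_j}.
$$
The sum of $\epsilon_j$ over all cells is at most $8nP^2|X_j|$. By (A),
\begin{equation}\label{e:up}
\sum_{b,j}\epsilon_j(\Phi(b,j))\le16nP^2\cdot\frac{\mu\Lambda m|Y|}\kappa .
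\end{equation}
We will contradict this bound.

Since $\frac1P\one_{X_j^f\cap f^{-1}(v)}\in\PP(U_j)$, the first inequality of Lemma~\ref{l:full} gives $|X_j^f\setminus T_j|\le P\delta|X_j|=|X_j|/(4P)$. So at least a fraction $1/(4P)$ of the triples have $\ell\in T_j\cap Z_i^f$. It follows that there is a set $Y_1\subseteq Y$ with $|Y_1|\ge|Y|/(8P)$ such that each $\ell\in Y_1$ lies in at least $\Lambda m/(8P)$ sets $T_j$ and at least $\Lambda m'/(8P)$ sets $Z_i^f$.

\paragraph{Step 4: choosing the signs.}
Call a bucket \emph{rich} at $\ell\in Y_1$ if it has at least $\Lambda m'/(16P\mu)$ receivers with $\ell\in Z_i^f$. By the bound on bucket sizes, at least $\mu/(32P)$ buckets are rich at each $\ell\in Y_1$. Let $W_{b,v}$ be the set of $\ell\in Y_1\cap f^{-1}(v)$ at which $b$ is rich. Property 2 of Lemma~\ref{l:dense} gives
$$
\lambda\one_{W_{b,v}}\in\sum_{i\in b}\PP(V_i),\qquad
\lambda=\frac m{Pm'}\cdot\frac{\Lambda m'}{16P\mu}\ge P^{17}.
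$$
Lemma~\ref{l:twist} now provides signs $\tau^{b,v}\in\TT$ and weights $\pi_i(\ell)$, for $i\in b$ and $\ell\in W_{b,v}$.

Call $b$ \emph{strong} at $\ell\in W_{b,v}$ if $\sum_{i\in b}\pi_i(\ell)\ge1/(2P)$. This happens for at least a fraction $1/(2P)$ of the points of $W_{b,v}$. So there are at least $|Y_1|\mu/(64P^2)$ strong pairs $(b,\ell)$. Consequently there is a set $Y_2\subseteq Y_1$ with $|Y_2|\ge|Y|/P^4$, at each point of which at least $\mu/P^3=P\kappa$ buckets are strong.

\paragraph{Step 5: the contradiction.}
Fix a pair $(b,j)$, and write $\Phi(b,j)=(v,\xi,a)$. Let $I(b,j)$ be the set of receivers $i\in b$ for which $(i,j)\in E_k$ has color $(f,\tau^{b,v})$. Put
$$
A(b,j)=\Big\{\ell\in W_{b,v}\cap T_j\cap\Omega_{\xi,a}:\ \sum_{i\in I(b,j)}\pi_i(\ell)\ge P^{-5}\Big\}.
$$
By \eqref{e:orth} and \eqref{e:special}, each space $H_{ij}V_i$ with $i\in I(b,j)$ lies in $U_j^\perp\cap\C^{X_j\cap f^{-1}(v)\cap\Omega_{\xi,a}}$. Its projection to $A(b,j)$ equals that of $\tau_i^{b,v}V_i$. Hence \eqref{e:rank} gives
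\begin{equation}\label{e:low}
\epsilon_j(\Phi(b,j))\ge P^{-10}|A(b,j)| .
\end{equation}

Now fix $\ell\in Y_2$ and $\xi\in\F_q$. Let $\mathcal B$ be the set of buckets strong at $\ell$, and let $J=\{j:\ell\in T_j\}$. Then $|\mathcal B|\ge\mu/P^3$ and $|J|\ge\Lambda m/P^2\ge P^{12}\kappa$. By (B), at least $|\mathcal B||J|/(2\kappa)$ pairs in $\mathcal B\times J$ are assigned the cell $(f(\ell),\xi,\ell(\xi))$.

For each $b\in\mathcal B$, apply \eqref{e:sample} to the weights $\pi_i(\ell)$, $i\in b$, and the color $(k,f,\tau^{b,f(\ell)})$. Its right side is at least $P^{-5}$. So at most $P^{11}$ of these pairs $(b,j)$ have $\ell\notin A(b,j)$. This leaves at least $|\mathcal B||J|/(4\kappa)$ pairs with $\ell\in A(b,j)$. Different values of $\xi$ give different pairs. Summing over $\ell$ and $\xi$ and using \eqref{e:low}, we obtain
$$
\sum_{b,j}\epsilon_j(\Phi(b,j))\ge\frac q{4P^{19}}\cdot\frac{\mu\Lambda m|Y|}\kappa .
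$$
With \eqref{e:up} this gives $q\le64nP^{21}<P^{22}$, contrary to the choice of $q$. Therefore $D<32nP^{70}\le\poly$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
We may assume that $k\ge2$. Keep $k$ users active and put $e=k(k-1)$. In the $e$ cross gains there are $a=\binom{2e-1}e$ monomials of degree $e$, and $b=\binom{2e}{e+1}\le2a$ monomials of degree $e+1$. Evaluate them on a group of $a+b\le4^e$ subchannels. Let $U$ and $W$ be the spans of the two resulting sets of vectors.

We have $H_{ij}U\subseteq W$ for $i\ne j$. The $a+b$ monomials spanning $H_{ii}U$ and $W$ are distinct, so their value vectors are independent for a generic channel. Thus $U_i=U$ and $V_i=W^\perp$ form a strategy on the group, with $ka/(a+b)\ge k/3$ dof. Disjoint groups of this size cover at least half of the $L$ subchannels.
\end{proof}

\end{document}
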